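\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\bn}{\bar\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

\title[Interior estimates without variational structure]{Interior estimates and Bernstein's theorem for anisotropic curvature equations without variational structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study graphs satisfying $\trace(a(\nu)A)=0$, where $A$ is the second fundamental form and $a$ is any smooth positive definite tensor field on the sphere of normals. In three independent variables we prove interior estimates for the gradient and the curvature, and show that entire solutions are affine. No symmetry, smallness or variational structure is assumed. We also prove an interior gradient estimate for the corresponding flow of surfaces in $\R^3$.
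\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\R^{n+1}$ be the graph of a function $u$ of $n$ variables, with gradient function $v=\sqrt{1+|Du|^2}$, upward normal $\nu=(-Du,1)/v$ and shape operator $A=d\nu$. Fix a smooth field $a$ of symmetric positive definite endomorphisms $a(\nu)$ of $\nu^\perp=T_\nu S^n$. If we put $a(\nu)\nu=0$ and $a^{ij}(Du)=a(\nu)e_i\cdot e_j$, then $\trace(aA)=-a^{ij}(Du)u_{ij}/v$. Motion with normal speed $-\trace(aA)$ is therefore given by
\begin{equation}\label{flow}
u_t=a^{ij}(Du)u_{ij},
\end{equation}
and the stationary graphs are the solutions of
\begin{equation}\label{eq}
a^{ij}(Du)u_{ij}=0.
\end{equation}
This is an \emph{equation of mean curvature type} in the sense of \cite{Si2} and \cite[Chapter 16]{GT}. Its coefficients depend only on the normal, and do so smoothly up to and including the horizontal normals.

\begin{example}
The identity gives the mean curvature. An anisotropic area integrand $F$ gives $a=FD^2F$, and then \eqref{flow} is anisotropic mean curvature flow. We call $a$ \emph{variational} if it is a positive multiple of some $D^2F$. In that case a multiple $e^fa$ satisfies the Codazzi equations on the sphere, which is an overdetermined condition.

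For instance, let $n=3$ and let $a(\nu)$ be the restriction to $\nu^\perp$ of a constant positive definite form $B$ with distinct eigenvalues. In an eigenbasis of $a$ the Codazzi equations require $f_ka^{jj}=-(B\nu)_k$ for all $j\neq k$. At a generic $\nu$ the eigenvalues of $a$ are distinct and $B\nu$ is not parallel to $\nu$, so this $a$ is not variational.
\end{example}

For mean curvature flow, local gradient estimates go back to Ecker and Huisken \cite{EH}, and the sharp bound in terms of the height is due to Colding and Minicozzi \cite{CM}. Clutterbuck \cite{Cl} found an estimate of this kind for $a=FD^2F$, when $F$ has a reflection symmetry and small third derivatives. The smallness controls a first order term in the equation for the gradient, whose coefficient is the product of $A$ and the derivative of $a$. Andrews and Clutterbuck \cite{AC} dispensed with these hypotheses for periodic solutions, where no localisation in space is needed. It is natural to ask whether interior estimates hold for every $a$.

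This question is already present for \eqref{eq}. When $a$ is variational, the interior gradient estimate of Bombieri, De Giorgi and Miranda \cite{BDM} extends to all dimensions, by work of Ladyzhenskaya and Ural'tseva \cite{LU} and Simon \cite{Si1}. Entire solutions of variational equations are affine for $n=2$ (Jenkins \cite{Je}) and $n=3$ (Simon \cite{Si3}), but not for $n=4$ (Mooney and Yang \cite{MY}). Recent work on the variational problem includes \cite{WWXZ,Ya}. Without variational structure, Simon \cite{Si2} proved interior estimates and Bernstein's theorem for $n=2$, using the quasiconformality of the Gauss map. To our knowledge, neither the gradient estimate nor Bernstein's theorem has been known for general $a$ when $n=3$.

We prove both. Here and below, $c$ and $C$ are positive constants depending only on $a$.

\begin{theorem}[Interior gradient estimate]\label{T1}
Let $n=3$, and let $u\in C^2(B_R(x_0))$ solve \eqref{eq}. Then
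\[
|Du(x_0)|\le\exp\left\{C\left(1+\frac{\sup u-u(x_0)}{R}\right)\right\}.
\]
\end{theorem}

Our main result is the following.

\begin{theorem}[Curvature estimate and Bernstein's theorem]\label{T2}
Let $n=3$, and let $u\in C^2(B_R(x_0))$ solve \eqref{eq}. Then
\[
|A|(x_0)\le C/R.
\]
In particular, every solution of \eqref{eq} on $\R^3$ is affine.
\end{theorem}

The exponential in Theorem \ref{T1} is needed even for minimal graphs \cite{Fi}. In view of \cite{MY}, three is the last dimension in which Theorem \ref{T2} can be expected for all $a$. For the flow we obtain an estimate in one dimension less.

\begin{theorem}[Interior estimate for the flow of surfaces]\label{T3}
Let $n=2$, and let $u$ be a smooth solution of \eqref{flow} on $Q=B_R(x_0)\times(t_0-R^2,t_0]$. Then
\[
|Du(x_0,t_0)|\le\exp\left\{C\Big(1+R^{-1}\osc_Q u\Big)^5\right\}.
\]
\end{theorem}

The power $5$ is not claimed to be sharp. We do not settle the gradient estimate for general $a$ when $n\ge4$ in \eqref{eq}, or when $n\ge3$ in \eqref{flow}.

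The idea behind Theorems \ref{T1} and \ref{T2} is to remove the first order term instead of estimating it. A steep graph over $\R^3$ is nearly a cylinder over a surface, and the normals of that surface lie in the equator $S^2\subset S^3$. By solving two linear elliptic problems on the equator, we write the linearised operator in divergence form with non-symmetric coefficients, up to errors that can be absorbed. This gives a stability inequality. It also gives an $L^2$ bound for the Euclidean mean curvature which is independent of the height, so that every solution is almost minimising for ordinary area.

Section \ref{S2} contains the construction on the sphere. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorem \ref{T3} in Section \ref{S5}.

\section{Some results regarding the coefficients}\label{S2}

Solutions of \eqref{eq} are smooth by Schauder theory. The tangent space of $\Sigma$ at a point is the tangent space of the sphere at $\nu$, so a tensor field $T$ on the sphere may be regarded as one on $\Sigma$. If $\bn$ and $\nabla$ are the connections of the sphere and of $\Sigma$, then $\nabla_iT=A_{il}\bn_lT$. Indices refer to orthonormal frames, and $\Div$ is the intrinsic divergence unless it is applied to a field on Euclidean space.

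Let $e$ be the vertical unit vector, $e^T$ its tangential part, and
\[
\ph=\nu\cdot e=1/v .
\]
Then $\nabla\ph=Ae^T$ and $\nabla e^T=-\ph A$. By the Codazzi equations, $\nabla^2\ph=\nabla_{e^T}A-\ph A^2$. Hence on any graph
\begin{equation}\label{jacobi}
e^T\cdot\nabla\trace(aA)=a^{ij}\nabla_i\nabla_j\ph+(\bn_ka^{ij})A_{ij}\nabla_k\ph+\ph\trace(aA^2).
\end{equation}

In the next two lemmas $b$ is a smooth positive definite symmetric tensor field on $S^2$. We write $\epsilon^{\alpha\gamma}$ for the area form, $(J\xi)^\gamma=\epsilon^{\alpha\gamma}\xi_\alpha$ for rotation by a right angle, and $\tilde b=J^TbJ$. The first lemma uses an invariant density and a stream function, a device familiar from homogenisation \cite{AL}.

\begin{lemma}\label{L:horizontal}
There are smooth functions $\lambda>0$ and $\sigma$ on $S^2$ such that the tensor $m^{\alpha\gamma}=\lambda b^{\alpha\gamma}+\sigma\epsilon^{\alpha\gamma}$ satisfies
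\[
(\bn_\beta m^{\alpha\gamma})A_{\alpha\beta}=\lambda(\bn_\gamma b^{\alpha\beta})A_{\alpha\beta}
\]
for every symmetric $A$ with $\trace(bA)=0$.
\end{lemma}

\begin{proof}
The tensor $\bn_\gamma b^{\alpha\beta}-\bn_\beta b^{\alpha\gamma}$ is antisymmetric in $\beta$ and $\gamma$, so it equals $\epsilon^{\beta\gamma}\xi^\alpha$ for a smooth vector field $\xi$. The difference of the two sides of the required identity is then the vector
\[
bA\bn\lambda+JA\bn\sigma-\lambda JA\xi .
\]
A trace-free $2\times2$ matrix $N$ satisfies $N=JN^TJ$. Thus $bA=JAbJ$, and the difference is $JA(bJ\bn\lambda+\bn\sigma-\lambda\xi)$.

It is therefore enough to make $\lambda\xi-bJ\bn\lambda$ a gradient. Since $S^2$ is simply connected, this is equivalent to
\[
\Div(\tilde b\,\bn\lambda+\lambda J\xi)=0 .
\]
By the Krein--Rutman theorem the operator on the left has a positive principal eigenfunction $\lambda$. Integration over $S^2$ shows that its eigenvalue is zero.
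\end{proof}

We shall use the following form of a theorem of Alexandrov, due to Han, Nadirashvili and Yuan \cite{HNY}. If $f\in W^{2,2}_{\rm loc}(\R^3)$ is homogeneous of degree one and solves a uniformly elliptic equation $\alpha^{ij}(x)f_{ij}=0$ with bounded measurable coefficients, then $f$ is linear.

\begin{lemma}\label{L:vertical}
For every smooth symmetric tensor field $B$ on $S^2$ there is a smooth vector field $Y$ such that $\sym\bn Y-B$ is a multiple of $b$ at each point.
\end{lemma}

\begin{proof}
Let $PY$ be the component of $\sym\bn Y$ orthogonal to $b$. Then $P$ is a first order operator between two bundles of rank two. If $\xi$ and $Y$ are non-zero, then $\sym(\xi\otimes Y)$ is non-zero with non-positive determinant, so it is not a multiple of $b$. Thus $P$ is elliptic, and it is onto provided that its adjoint is injective.

The kernel of the adjoint consists of the smooth symmetric tensors $T$ with $\Div T=0$ and $\trace(bT)=0$. For such a $T$, the tensor $\tilde T=J^TTJ$ is symmetric and satisfies the Codazzi equations. So the $\R^3$-valued one-form $\xi\mapsto\tilde T\xi$ is closed, and equals $dy$ for some $y:S^2\to\R^3$. Put $f(p)=p\cdot y(p/|p|)$. Then $Df(p)=y(p/|p|)$, and on the unit sphere $D^2f$ is $\tilde T$ extended by zero in the radial direction.

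Now $\trace(\tilde b\tilde T)=\trace(bT)=0$. Hence $f$ solves the uniformly elliptic equation whose coefficient matrix is $\tilde b(p/|p|)+p\otimes p/|p|^2$. By the theorem just quoted $f$ is linear, and so $T=0$.
\end{proof}

From now until the end of Section \ref{S4} we take $n=3$.

\begin{lemma}\label{L:M}
There are a smooth function $\lambda>0$ and a smooth tensor field $M$ on $S^3$, with $\sym M=\lambda a$, such that the vector
\[
\RR^k(\nu,A)=(\bn_lM^{ik})A_{il}-\lambda(\bn_ka^{ij})A_{ij}
\]
satisfies
\begin{equation}\label{error}
|\RR(\nu,A)|\le C\big(|\nu\cdot e|\,|A|+|Ae^T|\big)
\end{equation}
for all $\nu$ and all symmetric $A$ with $\trace(a(\nu)A)=0$.
\end{lemma}

\begin{proof}
Along the equator $S^2=\{\nu\cdot e=0\}$ the splitting $TS^3=TS^2\oplus\R e$ is parallel. We use Greek indices for the first summand and $z$ for the second. Let $b^{\alpha\beta}=a^{\alpha\beta}$, and take $\lambda$ and $m$ from Lemma \ref{L:horizontal}. Take $Y$ from Lemma \ref{L:vertical} with $B^{\alpha\beta}=\lambda(\bn_za)^{\alpha\beta}$. On the equator, set
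\[
M^{\alpha\gamma}=m^{\alpha\gamma},\qquad M^{\alpha z}=Y^\alpha,\qquad M^{z\alpha}=2\lambda a^{\alpha z}-Y^\alpha,\qquad M^{zz}=\lambda a^{zz}.
\]
Extend $\lambda>0$ and the antisymmetric part of $M$ smoothly to $S^3$, and require $\sym M=\lambda a$ everywhere.

Suppose that $\nu\in S^2$, $Ae=0$ and $\trace(aA)=0$. Then $A$ has only Greek components, and $\trace(bA)=0$. Only derivatives of $M$ along the equator occur in $\RR$. Lemma \ref{L:horizontal} gives $\RR^\gamma=0$, and Lemma \ref{L:vertical} gives
\[
\RR^z=(\bn_\beta Y^\alpha-B^{\alpha\beta})A_{\alpha\beta}=0 .
\]

For $|\nu\cdot e|\le\frac12$ the linear map $A\mapsto(Ae^T,\trace(aA))$ is onto $\nu^\perp\times\R$, so its kernels $\mathcal K_\nu$ form a smooth bundle. The restriction of $\RR$ to this bundle vanishes over the equator, and so has norm at most $C|\nu\cdot e|$. Any $A$ with $\trace(aA)=0$ lies within $C|Ae^T|$ of $\mathcal K_\nu$. This proves \eqref{error} for $|\nu\cdot e|\le\frac12$. For the remaining $\nu$ it follows from $|\RR|\le C|A|$.
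\end{proof}

\begin{lemma}\label{L:super}
There is a constant $K=K(a)>0$ such that, on any solution of \eqref{eq}, the functions $\psi=(1-e^{-K\ph})/K$ and $W=-\log\psi$ satisfy
\begin{equation}\label{super}
\Div(M\nabla\psi)\le-c\,\psi|A|^2,\qquad \Div(M\nabla W)\ge c\big(|A|^2+|\nabla W|^2\big).
\end{equation}
Moreover, $e^{-K}\ph\le\psi\le\ph$ and $\log v\le W\le\log v+K$.
\end{lemma}

\begin{proof}
The last assertions are elementary. We have
\[
\Div(M\nabla\ph)=\lambda a^{ij}\nabla_i\nabla_j\ph+(\bn_lM^{ik})A_{il}\nabla_k\ph .
\]
The left side of \eqref{jacobi} vanishes, and $Ae^T=\nabla\ph$. So \eqref{error} and Young's inequality give
\[
\Div(M\nabla\ph)=-\lambda\ph\trace(aA^2)+\RR\cdot\nabla\ph\le-c\,\ph|A|^2+C|\nabla\ph|^2 .
\]
Since
\[
\Div(M\nabla\psi)=e^{-K\ph}\big[\Div(M\nabla\ph)-K\lambda\,a\nabla\ph\cdot\nabla\ph\big],
\]
the first inequality in \eqref{super} holds for large $K$. The second follows from the identity $\Div(M\nabla W)=-\psi^{-1}\Div(M\nabla\psi)+\lambda\,a\nabla W\cdot\nabla W$.
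\end{proof}

\section{The gradient estimate}\label{S3}

We write points of $\R^4$ as $X=(x,z)$. Balls in $\R^3$ are denoted by $B_r$ and balls in $\R^4$ by $\BB_r$. Let $\mu$ be the area measure of $\Sigma$, so that $\ph\,d\mu=dx$, and let $H=\trace A$.

Let $E=\{z<u(x)\}$ be the subgraph of a function on $\Omega\subset\R^3$. The unit field $N(x,z)=\nu(x)$ on $\Omega\times\R$ has divergence $H(x)$. Therefore
\begin{equation}\label{calibration}
\int\eta\,d\mu=\int_E(D\eta\cdot N+\eta H)\,dx\,dz\qquad\text{for }\eta\in C^1_c(\Omega\times\R).
\end{equation}
We also recall the Michael--Simon inequality \cite{MS}: on a hypersurface of dimension $n\geq2$, every compactly supported Lipschitz function $f$ satisfies
\begin{equation}\label{MS}
\|f\|_{L^{n/(n-1)}(\mu)}\le C(n)\int(|\nabla f|+|Hf|)\,d\mu .
\end{equation}

\begin{lemma}\label{L:integral}
Let $u$ solve \eqref{eq} in $\Omega$, and let $X_0=(x_0,z_0)$.
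\begin{enumerate}
\item[(i)] For every Lipschitz function $\eta$ with compact support in $\Sigma$,
\[
\int(|A|^2+|\nabla W|^2)\eta^2\,d\mu\le C\int|\nabla\eta|^2\,d\mu .
\]
\item[(ii)] If $B_{2r}(x_0)\subset\Omega$, then $\int_{B_r(x_0)}|A|^2\,dx\le Cr$.
\item[(iii)] If $B_{4r}(x_0)\subset\Omega$, then $\mu(\BB_r(X_0))\le Cr^3$.
\item[(iv)] If $X_0\in\Sigma$ and $B_r(x_0)\subset\Omega$, then
\[
W(X_0)\le Cr^{-3}\int_{\BB_r(X_0)}W\,d\mu\qquad\text{and}\qquad\mu(\BB_r(X_0))\ge cr^3 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), multiply the second inequality of \eqref{super} by $\eta^2$, integrate by parts, and absorb the term containing $\eta|\nabla W||\nabla\eta|$.

For (ii), let $\eta=\eta(x)$ be a smooth cut-off supported in $B_{2r}(x_0)$ and equal to one on $B_r(x_0)$, with $|D\eta|^2+|D^2\eta|\le Cr^{-2}$. Its support in $\Sigma$ is compact. As $M$ is a smooth function of $\nu$,
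\[
|\Div(M^T\nabla\eta^2)|\le C(r^{-2}+r^{-1}\eta|A|).
\]
Multiply the first inequality of \eqref{super} by $\eta^2$ and integrate by parts twice. Since $\psi\,d\mu$ is comparable to $dx$,
\[
c\int|A|^2\eta^2\,dx\le-\int\psi\Div(M^T\nabla\eta^2)\,d\mu\le C\int_{B_{2r}(x_0)}(r^{-2}+r^{-1}\eta|A|)\,dx .
\]
Young's inequality gives (ii).

For (iii), apply \eqref{calibration} to a cut-off supported in $\BB_{2r}(X_0)$. By (ii) and the Cauchy--Schwarz inequality, $\int_{B_{2r}(x_0)}|H|\,dx\le Cr^2$, so both terms on the right are at most $Cr^3$.

For (iv), apply \eqref{MS} to $f^4$ and then use (i). This gives
\[
\|f\|^2_{L^6(\mu)}\le C\int(|\nabla f|^2+H^2f^2)\,d\mu\le C\int|\nabla f|^2\,d\mu
\]
for compactly supported $f$. The tensor $M$ is bounded and its symmetric part is uniformly positive. Moser's iteration, with ambient cut-offs, therefore shows that every smooth $f\ge0$ with $\Div(M\nabla f)\ge0$ satisfies $f(X_0)\le Cr^{-3}\int_{\BB_r(X_0)}f\,d\mu$. Take $f=W$ and $f=1$.
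\end{proof}

With these estimates we can follow the classical argument for minimal graphs, as in \cite[\S16.2]{GT}.

\begin{proof}[Proof of Theorem \ref{T1}]
Translate and rescale so that $x_0=0$, $u(0)=0$ and $R=16$. Let $L=\sup u$, which we may assume finite. Covering by unit balls and using Lemma \ref{L:integral}(iii), we find that $\Sigma\cap\{|x|\le3,\ z\ge-3\}$ has area at most $C(1+L)$. By Lemma \ref{L:integral}(i), the set $\Sigma'=\Sigma\cap\{|x|<2,\ z>-2\}$ then satisfies
\begin{equation}\label{column}
\int_{\Sigma'}(1+|A|^2+|\nabla W|^2)\,d\mu\le C(1+L).
\end{equation}

Let $\eta(x)$ be a cut-off supported in $B_2$ and equal to one on $B_1$, and let $\zeta(z)=\min\{(z+1)_+,2\}$. We have
\begin{equation}\label{eT}
\nabla z=e^T,\qquad |e^T|^2=1-\ph^2,\qquad\Div e^T=-H\ph,\qquad e^T\cdot\nabla\eta=-\ph\,\nu\cdot D\eta .
\end{equation}
The divergence theorem for the field $\zeta\eta We^T$ gives
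\[
\int\zeta'\eta W\,d\mu=\int\big[\zeta'\eta W\ph^2-\zeta\eta\,e^T\cdot\nabla W+\zeta W\ph\,(\nu\cdot D\eta+\eta H)\big]\,d\mu .
\]
Since $W\ph\le C$, the right side is at most $C\int_{\Sigma'}(1+|\nabla W|+|A|)\,d\mu$. By \eqref{column} this is at most $C(1+L)$. The left side is at least $\int_{\BB_1}W\,d\mu$. Lemma \ref{L:integral}(iv) now gives $\log v(0)\le W(0)\le C(1+L)$.
\end{proof}

The function $-u$ solves an equation of the same type. So Theorem \ref{T1} also holds with $u(x_0)-\inf u$ in place of $\sup u-u(x_0)$.

\section{The curvature estimate}\label{S4}

We first describe limits of solutions. For a sequence $u_k$ we write $\Sigma_k$, $E_k$, $\mu_k$ and so on. The perimeter of a set $G$ in an open set $U$ is denoted by $P(G;U)$.

\begin{lemma}\label{L:compact}
Let $u_k$ solve \eqref{eq} in $B_{R_k}$, where $R_k\to R\in(0,\infty]$. After passing to a subsequence, $E_k$ converges in $L^1_{\rm loc}(B_R\times\R)$ to a set $E$ of locally finite perimeter. Let $\mu_E$ be its perimeter measure, $\nu_E$ its outer normal, and $S=\spt\mu_E$. Then:
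\begin{enumerate}
\item[(i)] $\int f(X,\nu)\,d\mu_k\to\int f(X,\nu_E)\,d\mu_E$ for every $f\in C_c(B_R\times\R\times S^3)$.
\item[(ii)] $\Sigma_k\to S$ locally in the Hausdorff sense. If $R=\infty$, then $\mathcal H^3(S\cap\BB_r)\le Cr^3$ for all $r$.
\item[(iii)] There is $h\in L^2_{\rm loc}(B_R)$ such that, whenever $E\triangle G\Subset U\Subset B_R\times\R$,
\[
P(E;U)\le P(G;U)+\int_{E\triangle G}|h(x)|\,dx\,dz .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:integral}(ii) and (iii), we may assume that $E_k\to E$, that $\mu_k$ converges weakly to a measure $\mu_\infty$, and that $N_k\rightharpoonup N$ and $H_k\rightharpoonup h$ in $L^2_{\rm loc}$. Then $|N|\le1$ and $\Div N=h$. Passing to the limit in \eqref{calibration} gives
\[
\int\eta\,d\mu_\infty=\int_E(D\eta\cdot N+\eta h).
\]
On the other hand, by mollifying $N$ we see that
\[
\int_G(D\eta\cdot N+\eta h)\le\int\eta\,d\mu_G
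\]
for every $\eta\ge0$ and every set $G$ of locally finite perimeter.

Taking $G=E$ gives $\mu_\infty\le\mu_E$, and equality holds by lower semicontinuity. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} now gives (i). Taking $\eta$ supported in $U$ and equal to one near $\overline{E\triangle G}$ gives (iii).

The lower bound in Lemma \ref{L:integral}(iv) gives the Hausdorff convergence. The upper and lower area bounds pass to $\mu_E$, and a covering argument then bounds $\mathcal H^3(S\cap\BB_r)$.
\end{proof}

We say that $\Sigma$ is \emph{$\eps$-flat at scale $r$} if $u$ is defined on $B_r$, $u(0)=0$, and
\[
\Sigma\cap\BB_r\subset\{|X\cdot p|\le\eps r\}
\]
for some unit vector $p$. The vector $p$ may be horizontal, so $\Sigma$ need not be a graph over $p^\perp$. The next lemma is modelled on Savin's improvement of flatness \cite{Sa}. Lemma \ref{L:compact} is used to exclude multiple sheets.

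\begin{lemma}\label{L:flat}
There are $\eps_0,\theta\in(0,1)$, depending only on $a$, with the following property. If a solution of \eqref{eq} is $\eps$-flat at scale $r$ and $\eps\le\eps_0$, then it is $\eps/2$-flat at scale $\theta r$.
\end{lemma}

\begin{proof}
Let $D\subset\R^3$ be the ball of radius $\frac12$ about the origin. There is $C_0\ge1$ such that, if $g$ solves in $D$ a constant coefficient equation with the ellipticity ratio of some $a(p)$, and $|g|\le1$, then
\begin{equation}\label{taylor}
|g(y)-g(0)-Dg(0)\cdot y|\le C_0|y|^2\qquad\text{for }|y|\le\tfrac14 .
\end{equation}
Put $\theta=1/(4C_0)$. Suppose that the lemma fails for solutions $u_k$, with $r=1$, flatness $\eps_k\to0$ and directions $p_k\to p$.

\smallskip
\emph{Step 1: there is one sheet over most of $D$.} Apply Lemma \ref{L:compact}. We have $0\in S$ and $S\cap\BB_1\subset p^\perp$, so $E\cap\BB_1$ is a half-ball. Changing the sign of the $p_k$ if necessary, it is $\{X\cdot p<0\}\cap\BB_1$. Use convergent orthonormal coordinates $(y,s)$ with $s=X\cdot p_k$. For large $k$, the part of $\BB_1$ where $s<-\eps_k$ lies in $E_k$, and the part where $s>\eps_k$ lies outside $E_k$.

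Let $\mathcal C=D\times(-\frac12,\frac12)$. For each $y\in D$, the segment of $\mathcal C$ over $y$ meets $\Sigma_k$. Let $g_k^+(y)$ and $g_k^-(y)$ be the largest and smallest values of $s/\eps_k$ on the intersection. By Lemma \ref{L:compact}(i), $\mu_k(\mathcal C)\to|D|$. The area formula therefore gives
\begin{equation}\label{onesheet}
|\{g_k^+\ne g_k^-\}|\le\mu_k(\mathcal C)-|D|\to0 .
\end{equation}

\smallskip
\emph{Step 2: convergence in $L^1$.} On $\Sigma_k$ we have $a^{ij}\nabla_i\nabla_js=-(\nu\cdot p_k)\trace(aA)=0$. Hence $|\Div(a\nabla s)|\le C|A||\nabla s|$. Multiply by $s\eta^2$, where $\eta$ is a fixed cut-off supported in $\BB_1$ and equal to one on $\BB_{3/4}\supset\mathcal C$. By Young's inequality and Lemma \ref{L:integral}(i) and (iii),
\[
\int|\nabla s|^2\eta^2\,d\mu_k\le C\eps_k^2\int(|A|^2\eta^2+|\nabla\eta|^2)\,d\mu_k\le C\eps_k^2 .
\]
Define
\[
g_k(y)=\eps_k^{-1}\Big(\big|\{s:(y,s)\in E_k\cap\mathcal C\}\big|-\tfrac12\Big).
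\]
Then $-1\le g_k^-\le g_k\le g_k^+\le1$. By the divergence theorem, the total variation of $g_k$ in $D$ is at most $\eps_k^{-1}\int_{\mathcal C}|\nabla s|\,d\mu_k\le C$. Along a subsequence, $g_k\to g$ in $L^1(D)$. By \eqref{onesheet}, also $g_k^\pm\to g$ in $L^1(D)$.

\smallskip
\emph{Step 3: the envelopes.} We may assume that the closures of the sets $\{(y,s/\eps_k):(y,s)\in\Sigma_k\cap\mathcal C\}$ converge in Hausdorff distance to a compact set $\Gamma$. For $y\in D$, let $g^+(y)$ and $g^-(y)$ be the largest and smallest heights of $\Gamma$ over $y$. These functions are upper and lower semicontinuous respectively.

Let $q$ be smooth, and suppose that $g^+-q$ has a strict local maximum at $y_0$. Maximise $s/\eps_k-q(y)$ over the part of $\Sigma_k\cap\mathcal C$ lying over a small closed ball about $y_0$. The maximum is attained over points $y_k\to y_0$. Near such a point, $\Sigma_k$ is a graph $s=\gamma(y)$ with $E_k$ below it, and
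\[
D\gamma=\eps_kDq,\qquad D^2\gamma\le\eps_kD^2q\qquad\text{at }y_k .
\]
The equation reads $a_k^{ij}\gamma_{ij}=0$ there, where $a_k$ converges to the matrix $a_0$ of $a(p)$. So $a_0^{ij}q_{ij}(y_0)\ge0$. Thus $g^+$ is a viscosity subsolution of $a_0^{ij}g_{ij}=0$. In the same way $g^-$ is a supersolution.

\smallskip
\emph{Step 4: the envelopes agree.} Let $y_0$ be a Lebesgue point of $g$, and let $\delta>0$. For small $\rho$ and then large $k$, we have $g_k^+\le g^+(y_0)+2\delta$ on $\overline B_\rho(y_0)$, and $g_k^+\ge g^+(y_0)-\delta$ at some point of $B_{\rho/8}(y_0)$. Put $\kappa=32\delta/\rho^2$. For each $\xi\in B_{\rho/8}(y_0)$, maximise
\[
s/\eps_k-\tfrac\kappa2|y-\xi|^2
\]
over the part of $\Sigma_k\cap\mathcal C$ lying over $\overline B_\rho(y_0)$. The maximum is at least $g^+(y_0)-2\delta$, and it is not attained over the boundary of the ball.

At a maximum point, $\Sigma_k$ is locally a graph $s=\gamma(y)$ with
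\[
\xi=y-\frac{D\gamma}{\eps_k\kappa},\qquad D^2\gamma\le\eps_k\kappa I .
\]
For large $k$ the slope is small, so the equation gives $|D^2\gamma|\le C\eps_k\kappa$. The map from maximum points to $\xi$ therefore has Jacobian at most $C$. These points are the highest in their segments, so they project injectively to $D$. The area formula gives
\[
|\{g_k^+\ge g^+(y_0)-2\delta\}\cap B_\rho(y_0)|\ge c\rho^3 .
\]
Letting $k\to\infty$, then $\rho\to0$, then $\delta\to0$, we obtain $g(y_0)\ge g^+(y_0)$. Similarly $g(y_0)\le g^-(y_0)$. Since $g^-\le g^+$, it follows that $g^+=g^-$ almost everywhere.

After a linear change of variables, $g^+$ is subharmonic and $g^-$ is superharmonic. The mean value inequalities show that they agree everywhere. So over $D$, the set $\Gamma$ is the graph of a smooth solution $g$ of $a_0^{ij}g_{ij}=0$, with $g(0)=0$. By \eqref{taylor}, for large $k$,
\[
|s-\eps_kDg(0)\cdot y|\le\theta\eps_k/2\qquad\text{on }\Sigma_k\cap\BB_\theta .
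\]
Thus $\Sigma_k$ is $\eps_k/2$-flat at scale $\theta$, a contradiction.
\end{proof}

The last lemma says that a solution is nearly flat at a point where it is very steep. We pass to limits at heights $\pm\infty$, as is customary in work on De Giorgi's conjecture \cite{AmC}, and use a logarithmic cut-off in the horizontal variables.

\begin{lemma}\label{L:steep}
In Lemma \ref{L:compact}, suppose that $R=\infty$, and that there are points $X_k\in\Sigma_k$ with $X_k\to0$ and $v_k(X_k)\to\infty$. Then in some ball about the origin, $E$ coincides with a half-space whose boundary contains the origin.
\end{lemma}

\begin{proof}
By Theorem \ref{T1}, applied to $u_k$ and $-u_k$,
\begin{equation}\label{tall}
\sup_{B_r}u_k\to+\infty,\qquad\inf_{B_r}u_k\to-\infty\qquad\text{for every }r>0 .
\end{equation}
The sets $E-te$ decrease as $t$ increases. As $t\to\pm\infty$ they converge to sets $E^\pm$ which are invariant under vertical translations, and $E^+\subset E\subset E^-$. Two nested half-balls with the same centre and radius coincide. So it is enough to prove the conclusion for $E^+$ and $E^-$. We treat $E^+$; the other case is the same.

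\smallskip
\emph{Step 1: heights at which the curvature is small.} Fix an integer $j\ge2$, and put $m=j^2$ and $L=je^{2m}$. For large $k$, covering by balls and using Lemma \ref{L:integral}(iii) gives
\[
\mu_k(\{|x|\le r,\ |z|\le4L\})\le Cr^2L\qquad\text{for }0<r\le L .
\]
Apply Lemma \ref{L:integral}(i) with $\eta=\eta_1(x)\eta_2(z)$. Here $\eta_1$ falls from $1$ to $0$, linearly in $\log|x|$, on $j\le|x|\le je^m$, and $\eta_2$ falls linearly from $1$ to $0$ on $3L\le|z|\le4L$. Summing over the shells $je^i\le|x|\le je^{i+1}$, we obtain
\[
\int_{\{|x|\le j,\ |z|\le3L\}}|A|^2\,d\mu_k\le C\Big(\frac Lm+\frac{j^2e^{2m}}L\Big)\le\frac{CL}m .
\]
Averaging over heights, we find $t\in[L,2L]$, depending on $k$, such that
\[
\int_{\BB_j(te)}|A|^2\,d\mu_k\le Cj/m=C/j .
\]

Choose $k=k_j$ so large that, in addition, $|(E_k\triangle E)\cap\BB_{3L}|\le1/j$, and $u_k$ takes all values in $[-2L,2L]$ on $B_{1/j}$. This is possible by \eqref{tall}. Let $t_j$ be the corresponding height. The solutions $u_{k_j}-t_j$ have subgraphs converging to $E^+$. Their graphs pass within $1/j$ of the origin, and satisfy $\int_{\BB_j}|A|^2\,d\mu\to0$. Apply Lemma \ref{L:compact} to this sequence. It gives a set $S^+=\spt\mu_{E^+}$ containing the origin, and a function $h\in L^2_{\rm loc}(\R^3)$.

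\smallskip
\emph{Step 2: $S^+$ is a finite union of hyperplanes.} Let $f\in C_c^\infty(\R^4\times S^3)$, and let $Y$ be a smooth tangent vector field on $S^3$. On any graph, $f(X,\nu)Y(\nu)$ is a tangent field with divergence $Y(\nu)\cdot D_Xf+O(|A|)$. By Step 1 and Lemma \ref{L:compact}(i),
\[
\int Y(\nu_{E^+})\cdot D_Xf(X,\nu_{E^+})\,d\mu_{E^+}=0 .
\]
Let $\hat\mu$ be the image of $\mu_{E^+}$ under $X\mapsto(X,\nu_{E^+}(X))$. The identity says that $\hat\mu$ is invariant under each flow $(X,\nu)\mapsto(X+tY(\nu),\nu)$, and hence so is its support.

Every $X\in S^+$ is the projection of some $(X,\nu)\in\spt\hat\mu$, and then $X+\nu^\perp\subset S^+$. So $S^+$ is a union of hyperplanes. There are finitely many, since $\mathcal H^3(S^+\cap\BB_r)\le Cr^3$ for all $r$. They are vertical, since $S^+$ is invariant under vertical translations.

\smallskip
\emph{Step 3: the hyperplanes do not cross.} Suppose that two of them meet in $\ell\times\R$, where $\ell\subset\R^3$ is a line. Choose a point of $\ell\times\R$ that lies only on those hyperplanes which contain $\ell\times\R$. Near this point they divide space into wedges of angle less than $\pi$, which lie alternately inside and outside $E^+$.

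From a wedge inside $E^+$ remove a prism $T_r\times[0,l]^2$. Here $[0,l]^2$ is a small fixed square in $\ell\times\R$ with one side vertical, and $T_r$ is the isosceles triangle with legs of length $r$ at the tip of the wedge. The perimeter decreases by at least $c'r-C'r^2$, where $c',C'>0$ are independent of $r$. The integral in Lemma \ref{L:compact}(iii) is
\[
l\int_{T_r\times[0,l]}|h|\,dx\le l^{3/2}\,r\,\|h\|_{L^2(T_r\times[0,l])}=o(r).
\]
This is a contradiction for small $r$.

So $S^+$ consists of finitely many parallel hyperplanes, one of which contains the origin. Near the origin, $E^+$ is a half-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that the estimate fails. Shrinking the balls slightly, choose points which maximise the product of $|A|(x)$ and the distance from $x$ to the boundary. After translating and rescaling, we have solutions $u_k$ on $B_{R_k}$ with
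\[
R_k\to\infty,\qquad u_k(0)=0,\qquad|A|(0)=1,\qquad|A|\le2 .
\]
The sheet of $\Sigma_k$ through the origin is a graph over a disc of fixed radius in its tangent plane. By Schauder estimates these graphs are bounded in $C^{2,\alpha}$ on a smaller disc. Since $|A|(0)=1$, there is $\delta>0$ such that, for large $k$, $\Sigma_k$ is not $\delta$-flat at scale $1$.

Put $\eps_1=\theta\min\{\delta,\eps_0\}$. We claim that for large $k$,
\begin{equation}\label{notflat}
\Sigma_k\text{ is not $\eps_1$-flat at any scale }r\in[1,R_k].
\end{equation}
Otherwise, repeated use of Lemma \ref{L:flat} would make $\Sigma_k$ $\eps_1$-flat at a scale in $[1,\theta^{-1})$, and hence $\delta$-flat at scale $1$.

Suppose first that there is $\Lambda$ such that, for every $\rho$, we have $v_k\le\Lambda$ on $\Sigma_k\cap\BB_\rho$ for all large $k$. Integrating along rays from the origin shows that $|Du_k|\le\Lambda$ on $B_{\rho/\Lambda}$, so the equation is uniformly elliptic there. Apply the interior H\"older estimate for the gradient \cite[Theorem 13.6]{GT}, after rescaling this ball to unit size. It gives
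\[
\osc_{B_1}Du_k\le C'\rho^{-\alpha},
\]
where $C'$ and $\alpha>0$ depend only on $a$ and $\Lambda$. For large $\rho$ this contradicts \eqref{notflat}.

Otherwise, for every $j$ there are $\rho_j\ge1$ and $k_j\ge j$, with $R_{k_j}\ge j^2\rho_j$, such that $v_{k_j}>j$ at some point of $\Sigma_{k_j}\cap\BB_{\rho_j}$. Shrink $\Sigma_{k_j}$ by the factor $j\rho_j$. The resulting sequence satisfies the hypotheses of Lemma \ref{L:steep}, so a subsequence converges to a half-space in some ball $\BB_{2r}$. By Lemma \ref{L:compact}(ii), $\Sigma_{k_j}$ is $\eps_1$-flat at scale $rj\rho_j$ for large $j$ in this subsequence. This again contradicts \eqref{notflat}, and the estimate is proved.

For an entire solution, let $R\to\infty$ to see that $A$ vanishes identically.
\end{proof}

\section{Interior estimate for the flow of surfaces}\label{S5}

Now let $n=2$, so that the equator is a circle. The first order term in \eqref{jacobi} will be removed by a suitable weight in the area element.

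\begin{proof}[Proof of Theorem \ref{T3}]
Rescale so that $Q=B_2\times(-4,0]$. Put $L=1+\osc_Qu$, and subtract a constant so that $|u|\le L$. Let $V=-\trace(aA)$ be the normal speed, and let $\partial_t$ denote the derivative along normal trajectories. Then $\partial_t\nu=-\nabla V$ and $\partial_t\,d\mu=VH\,d\mu$. In particular, $\partial_t\ph$ is equal to the right side of \eqref{jacobi}.

\smallskip
\emph{Step 1: the weight.} Near the equator let $\tau$ be a horizontal unit vector in $\nu^\perp$. On the equator, as before, $z$ denotes the direction $e$. Choose a smooth function $\omega>0$ on $S^2$ such that, on the equator,
\[
\omega=1,\qquad\bn_z\omega=\frac{(\bn_za)^{\tau\tau}-(\bn_\tau a)^{\tau z}}{a^{\tau\tau}} .
\]
Define
\[
\PP f=\omega\,\partial_tf+V\bn\omega\cdot\nabla f-\Div(\omega a\nabla f),\qquad H_\omega=\omega H+(\bn_k\bn_l\omega)A_{kl}.
\]
Since $\partial_t\omega=-\bn\omega\cdot\nabla V$, integration by parts gives, for compactly supported $f$,
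\begin{equation}\label{transport}
\frac d{dt}\int f\omega\,d\mu=\int\big(\omega\,\partial_tf+V\bn\omega\cdot\nabla f+fVH_\omega\big)\,d\mu .
\end{equation}
By \eqref{jacobi}, $\PP\ph=\omega\ph\trace(aA^2)+\RR\cdot\nabla\ph$, where now
\[
\RR^k=\omega(\bn_ka^{ij})A_{ij}-\trace(aA)\bn_k\omega-\bn_l(\omega a^{ik})A_{il}.
\]

If $\nu$ is on the equator and $A=\kappa\,\tau\otimes\tau$, the choice of $\omega$ gives $\RR=0$ and $VH_\omega=-a^{\tau\tau}\kappa^2$. For any $\nu$ near the equator, $A$ differs from a multiple of $\tau\otimes\tau$ by at most $C|Ae^T|=C|\nabla\ph|$. Hence
\begin{equation}\label{parerror}
|\RR|\le C(\ph|A|+|\nabla\ph|),\qquad VH_\omega\le-c|A|^2+C(\ph|A|^2+|\nabla\ph|^2).
\end{equation}
Away from the equator these bounds hold because $\ph$ is bounded below.

As in Lemma \ref{L:super}, for large $K$ the function $\psi=(1-e^{-K\ph})/K$ satisfies $\PP\psi\ge c\,\psi|A|^2$. In this section we put $W=1-\log\psi\ge1$. Then
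\[
\PP W\le-c(|A|^2+|\nabla W|^2),\qquad|\nabla\ph|\le C\ph|\nabla W|,\qquad\ph W\le C .
\]

\smallskip
\emph{Step 2: a mean value inequality.} Let $\eta(x,t)\ge0$ be a smooth cut-off, and let $p\ge2$. We have
\[
\PP(W^p)\le-cpW^{p-1}(|A|^2+|\nabla W|^2)-cp^2W^{p-2}|\nabla W|^2 .
\]
By \eqref{parerror},
\[
W^pVH_\omega\le-cW^p|A|^2+CW^{p-1}(|A|^2+|\nabla W|^2).
\]
The last term is absorbed by $\PP(W^p)$ when $p\ge p_0$, for some integer $p_0=p_0(a)\ge2$. Put $f=W^p\eta^2$ in \eqref{transport}, and use $|\partial_t\eta|\le|\eta_t|+C|A||D\eta|$. Young's inequality gives
\begin{multline}\label{energy}
\frac d{dt}\int W^p\eta^2\omega\,d\mu+c\int\big(W^p|A|^2+W^{p-1}|\nabla W|^2+|\nabla W^{p/2}|^2\big)\eta^2\,d\mu\\
\le C\int W^p(|D\eta|^2+\eta|\eta_t|)\,d\mu
\end{multline}
for all $p\ge p_0$, with constants independent of $p$.

Applying \eqref{MS} to $f^2$ gives
\[
\int f^4\,d\mu\le C\int f^2\,d\mu\int(|\nabla f|^2+|A|^2f^2)\,d\mu .
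\]
With $f=W^{p/2}\eta$, this and \eqref{energy} yield
\[
\iint W^{2p}\eta^4\,d\mu\,dt\le C\Big(\iint W^p(|D\eta|^2+\eta|\eta_t|)\,d\mu\,dt\Big)^2
\]
whenever $\eta$ vanishes initially. Moser's iteration with $p=2^ip_0$ then gives
\begin{equation}\label{parmean}
W(0,0)^{p_0}\le C\int_{-1}^0\int_{\{|x|<1\}}W^{p_0}\,d\mu\,dt .
\end{equation}

\smallskip
\emph{Step 3: the integral bound.} Fix $p=p_0$ and $m=4p+2$. Let $\chi(x,t)\in[0,1]$ be a smooth cut-off, equal to one on $B_1\times[-1,0]$ and supported in $B_{3/2}\times[-2,0]$. All double integrals below are with respect to $d\mu\,dt$ over the support of $\chi$. Note that $\iint\ph\le C$. Put
\[
I=\iint W^p\chi^m,\qquad I_0=\iint\chi^{m-2p}.
\]
We bound $I$, and may assume that $I\ge1$. Taking $\eta=\chi^{(m+2)/2}$ in \eqref{energy} gives
\begin{equation}\label{Ibound}
\iint(|A|^2+W^{p-1}|\nabla W|^2)\chi^{m+2}\le CI .
\end{equation}

By \eqref{eT}, the divergence theorem for the field $zfe^T$ reads
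\[
\int f\,d\mu=\int\big[f\ph^2-z\,(e^T\cdot\nabla f-fH\ph)\big]\,d\mu ,
\]
and $|e^T\cdot\nabla\chi|\le C\ph$. First take $f=\chi^{m-2p}$. Since $2(m-2p)=m+2$, the Cauchy--Schwarz inequality and \eqref{Ibound} give
\[
I_0\le CL\iint\ph\,(1+|A|\chi^{m-2p})\le CLI^{1/2}.
\]
Next take $f=W^p\chi^m$, and use $\ph W^p\le C\ph^{1/2}$. This gives
\begin{align*}
I&\le CL\iint\Big[W^{p-1}|\nabla W|\chi^m+\ph^{1/2}(\chi^{m-1}+|A|\chi^m)\Big]\\
&\le CLI^{1/2}\Big[\Big(\iint W^{p-1}\chi^{m-2}\Big)^{1/2}+1\Big].
\end{align*}
By H\"older's inequality, $\iint W^{p-1}\chi^{m-2}\le I^{1-1/p}I_0^{1/p}$. Therefore
\[
I\le CL^{1+\frac1{2p}}I^{1-\frac1{4p}},
\]
and so $I\le CL^{4p+2}$. Finally, \eqref{parmean} gives $\log v(0,0)\le W(0,0)\le CL^{4+2/p}\le CL^5$.
\end{proof}

\end{document}
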